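\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,tikz,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cr}{\widetilde{\mathcal{C}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Inapproximability of unknotting number]{Bar-Natan homology and the inapproximability of unknotting number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for some $\delta>0$, it is NP-hard to approximate the unknotting number of a knot with a $c$-crossing diagram within a factor of $c^{\delta}$. The proof turns any monotone Boolean circuit into a knot whose unknotting number is exactly the least number of inputs that must be switched on to satisfy the circuit. The lower bound comes from Bar-Natan homology.
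\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{Ali}, Alishahi associated to a crossing change a pair of chain maps between Bar-Natan complexes, and obtained from them a lower bound for the unknotting number $u(K)$. Like Rasmussen's bound $|s(K)|/2$ \cite{Ras} and the bounds in \cite{AD,ILM,LMZ}, it addresses a basic question: how well can $u(K)$ be estimated from a diagram? A diagram with $c$ crossings gives $u(K)\le c/2$ at no cost. We will show that, unless $\mathrm{P}=\mathrm{NP}$, every efficient estimate is sometimes wrong by a power of $c$.

\begin{thm}\label{thm:main}
There is a constant $\delta>0$ for which the following problem is NP-hard. Given a $c$-crossing diagram of a knot $K\subset S^3$ and a positive integer $k$, distinguish between
\[u(K)\le k\qquad\text{and}\qquad u(K)>c^{\delta}k.\]
\end{thm}

So no polynomial time procedure always finds an unknotting sequence within a factor $c^\delta$ of the shortest one, unless $\mathrm{P}=\mathrm{NP}$. Likewise, lower bounds that have short checkable certificates cannot always come within that factor, unless $\mathrm{NP}=\mathrm{coNP}$. Theorem~\ref{thm:main} rests on an exact computation of unknotting numbers.

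\begin{defn}
A \emph{monotone circuit} $\Gamma$ is an acyclic network of two-input AND and OR gates, one of which is the output. Its \emph{weight} $w(\Gamma)$ is the least number of inputs that must be set to $1$ for the output to be $1$.
\end{defn}

\begin{thm}\label{thm:realize}
From a monotone circuit $\Gamma$ one can construct in polynomial time a diagram of a knot $K_\Gamma$ with trivial Alexander polynomial such that
\[u(K_\Gamma)=g_4(K_\Gamma)=-s(K_\Gamma)/2=w(\Gamma).\]
The unknotting number is realized in this diagram.
\end{thm}

Here $g_4$ is the smooth slice genus, and $s$ is taken over $\Z/2\Z$. Thus Theorem~\ref{thm:main} holds even if the optimal crossing changes are promised to be visible in the diagram. It also holds for every invariant between $|s|/2$ and $u$, such as the invariant $\lambda^0$ of \cite{LMZ}, which combines the bounds of Rasmussen and Alishahi. A second consequence concerns small unknotting numbers.

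\begin{cor}\label{cor:param}
For every computable function $F$, it is $\mathrm{W[P]}$-hard, with parameter $k$, to distinguish $u(K)\le k$ from $u(K)>\max(k,F(k))$.
\end{cor}

The knot $K_\Gamma$ is obtained from an unknot by adding full twists. It is arranged so that a crossing change at an input frees a band, whose retraction frees other bands, and so on through the circuit. This gives the upper bound. For the lower bound, removing the twists induces a degree preserving chain map
\[f:\Cr(K_\Gamma)\to\Cr(\mathrm{unknot})\simeq\F[h]\]
of reduced Bar-Natan complexes, which is nonzero on homology. We prove that the induced map is divisible by $h^{w(\Gamma)}$.

For links with arbitrarily many components, de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST} and Koenig and Tsvietkova \cite{KT} showed that the unlinking number is NP-hard to compute exactly. The latter authors conjectured the same for knots, and Theorem~\ref{thm:main} contains that statement. From both papers we take the idea of using doubled strands for variables and Brunnian tangles for clauses. Their lower bounds use sublinks, which a knot does not have. Also, each of their variables costs a crossing change whatever the formula is, so the two outcomes differ by a bounded factor. A large gap requires gates that cost nothing, and providing them is the main work here.

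Several other ideas are borrowed. Rozansky \cite{Roz} identified an infinite twist with a projective resolution; see also \cite{Wil}. Manolescu, Marengon, Sarkar and Willis \cite{MMSW} used this to show that the twists we add cannot increase $s$. Lemma~\ref{lem:J} was suggested by the theorem of Sullivan and Zhang \cite{SZ} that parallel belts imitate an infinite twist. The knot in that lemma is strongly $2$-trivial in the sense of \cite{HL}, and is a relative of the doubled Borromean rings in \cite{Lev}. The problem of approximating $w(\Gamma)$ comes from \cite{ABMP}, and Dinur and Safra \cite{DS} proved it NP-hard within a factor $2^{\log^{1-\epsilon}n}$. With Theorem~\ref{thm:realize}, that already excludes every polylogarithmic factor for $u$. To reach a power of $c$ we include a short hashing argument in the spirit of Umans \cite{Uma} and Marx \cite{Mar}.

The sections are arranged as follows. Section~\ref{sec:background} recalls Bar-Natan complexes of tangles and estimates the gradings in a few of them. Section~\ref{sec:knots} builds a knot from a Boolean formula and explains how to simplify it. Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:circuits} proves the results stated above, and Section~\ref{sec:examples} has examples.

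\section{Background}\label{sec:background}

\subsection{Bar-Natan complexes of tangles}\label{sec:BN}
Let $\F=\Z/2\Z$ and $R=\F[h]$. We use the category of crossingless tangles and dotted cobordisms \cite{BN05} for the Frobenius algebra $R[x]/(x^2+hx)$. A dot at a point $p$ is written $x_p$, and adding a handle is multiplication by $h$. A saddle has quantum degree $-1$, while a dot and $h$ have degree $-2$. We write $t^iq^j$ for a shift by $i$ in homological and $j$ in quantum grading. An oriented tangle diagram $T$ has a complex $[T]$, whose homotopy type is an isotopy invariant. A positive crossing occupies homological degrees $0,1$ and a negative crossing degrees $-1,0$. Stacking is written as a product. The identity tangle on $k$ strands is $1_k$, and $e$ is the cup-cap tangle on two strands.

A circle is isomorphic to $q\emptyset\oplus q^{-1}\emptyset$, so we only need crossingless tangles without circles. We call these \emph{matchings}. Morphisms between two matchings have an $R$-basis of \emph{basic cobordisms}, which are unions of disks with at most one dot each. Every such disk meets the target, and every basic cobordism other than an identity has negative degree. By Gaussian elimination \cite{BN07}, a bounded complex is homotopy equivalent to a \emph{minimal} complex, whose terms are shifted matchings and whose differential has no identity components. A matching $D$ \emph{occurs at} $(i,j)$ if $t^iq^jD$ is a term. The same language applies modulo $h$.

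We often place a complex $Y$ in a box of a larger diagram. The result is filtered by the homological degree of $Y$, with one \emph{piece} for each term of $Y$. By the homological perturbation lemma, there is a filtered homotopy equivalence that replaces each piece by its minimal complex. So every term of the minimal complex of the whole comes from the minimal complex of a piece. The same holds for several boxes. In our boxes each term of $Y$ can be oriented compatibly with the outside. Hence each piece is the complex of an oriented diagram, shifted by the bigrading of the term.

Fix a matching $\one$, which is $1_k$ unless we say otherwise. Let $\cS$ be the additive functor to graded $\F$-vector spaces that sends $\one$ to $\F$, and kills all other matchings and all morphisms of negative degree between matchings. The homology of $\cS(Y)$ records where $\one$ occurs in the minimal complex of $Y$. For $(k,k)$-tangles we have $\cS(YY')=\cS(Y)\otimes\cS(Y')$.

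\subsection{The $s$-invariant and crossing change maps}
Cut a knot $K$ open at a basepoint and set the dot on the resulting arc to zero. This gives the reduced complex $\Cr(K)$ of free $R$-modules. For the unknot it is equivalent to $R$. In general, its homology modulo torsion is a copy of $R$ generated in bidegree $(0,s(K))$, and
\begin{equation}\label{eq:s}
|s(K)|/2\le g_4(K)\le u(K);
\end{equation}
see \cite{Ras,MTV} and \cite[Section 3]{KWZ}.

If two points $p,p'$ of a strand are separated by one crossing, then $x_p+x_{p'}\simeq h$, by a homotopy supported at that crossing \cite[Lemma 2.1]{Ali}. So $x_p\simeq x_{p'}$ if they are separated by an even number of crossings. This is the case for points on adjacent, oppositely oriented strands of a knot diagram.

Let $\tau_k$ be the right-handed full twist on $k$ alternately oriented strands. Gaussian elimination gives the familiar complex
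\begin{equation}\label{eq:tau2}
[\tau_2^n]\simeq\left(t^{-2n}q^{-4n}1_2\to t^{-2n+1}q^{-4n+1}e\to\cdots\to t^{-1}q^{-3}e\to q^{-1}e\right).
\end{equation}
The first arrow is a saddle, and the last is the sum of the dots on the two arcs of $e$. Saddles from and to the last term define chain maps
\[\phi:[\tau_2^n]\to 1_2\qquad\text{and}\qquad\gamma:q^{-2}1_2\to[\tau_2^n]\]
with $\phi\gamma=x_1+x_2+h$. For $n=1$ these are a form of the crossing change maps of \cite{Ali}, and also $\gamma\phi\simeq x_1+x_2+h$. The homotopy consists of the identity of $e$ and the saddle $e\to 1_2$. Inside a knot diagram, $x_1+x_2+h\simeq h$.

\begin{lem}\label{lem:divisible}
Suppose that removing a twist $\tau_2$ from a knot diagram $K$ gives an unknot, and that $s(K)\le-2$. Then $\phi:\Cr(K)\to R$ is null-homotopic modulo $h$.
\end{lem}
\begin{proof}
Since $\phi\gamma=h$, the class $\gamma(1)$ is not torsion. It has degree $-2\ge s(K)$, so it generates the homology modulo torsion. As $R$ is a PID, there is a chain map $\pi:\Cr(K)\to R$ with $\pi\gamma=\mathrm{id}$. Then $\phi=\pi\gamma\phi\simeq h\pi$.
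\end{proof}

\subsection{Complexes on four strands}
Let $k$ be $0$ or $2$, and put $d=(4-k)/2$. Let $c_a$ run over the matchings with four upper endpoints, $k$ lower endpoints and $k$ through strands, and let $\bar c_a$ be their reflections. There are two of them for $k=0$. For $k=2$ there are three, where $c_a$ joins the points $a$ and $a+1$; in this case we write $e_a=c_a\bar c_a$. For a $(4,4)$-matching $D$ define
\[\sB(D)=q^{-d}\bigoplus_{a,b}\cS(\bar c_aDc_b).\]
As in \cite{Kh}, the saddle cobordisms $c_b\bar c_b\to1_4$ make $\Lambda=\sB(1_4)$ an algebra with idempotents $\epsilon_a$, and make $\sB$ a functor to $\Lambda$-bimodules. We have $\sB(c_a\bar c_b)=q^d\Lambda\epsilon_a\otimes\epsilon_b\Lambda$. Denote the simple and projective modules at $\epsilon_a$, on either side, by $S_a$ and $P_a$.

For $k=0$, $\Lambda$ is Khovanov's twelve-dimensional arc algebra. In characteristic two a product of three saddles vanishes. Hence $\Lambda=\mathcal Z\otimes\F[z]/(z^2)$, where $z$ is the dot at the first endpoint and $\mathcal Z$ is the path algebra of an oriented $2$-cycle modulo paths of length three. Over $\mathcal Z$ there is an exact sequence $0\to q^{-3}S_b\to q^{-1}P_b\to P_a\to S_a\to0$ for $a\ne b$. Since $z$ has degree $-2$, for all $a,b$ we get
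\begin{equation}\label{eq:tor0}
\Tor_n^\Lambda(S_a,S_b)\ \text{lies in quantum degrees}\ \le-\lfloor 3n/2\rfloor.
\end{equation}
For $k=2$, $\Lambda$ is the zigzag algebra of a path with three vertices, as in \cite{KS}. The exact sequence
\[0\to q^{-4}S_2\to q^{-2}P_2\to q^{-1}(P_1\oplus P_3)\to P_2\to S_2\to0\]
shows that
\begin{equation}\label{eq:tor2}
\Tor_n^\Lambda(S_2,S_2)\ \text{lies in quantum degrees}\ \le-\lfloor 4n/3\rfloor.
\end{equation}

\begin{lem}\label{lem:tor}
Let $Y$ be a bounded minimal complex of $(4,4)$-tangles, and $Y'$ a complex of $(k,k)$-tangles with $Yc_b\simeq c_bY'$ for all $b$. If $c_a\bar c_b$ occurs in $Y$ at $(i,j)$, then one of the following holds.
\begin{enumerate}
\item[(i)] $\cS(Y')$ has homology in some bidegree $(i',j')$, and $\Tor_{i'-i}(S_a,S_b)$ is nonzero in degree $j+d-j'$.
\item[(ii)] A matching $D$ with more than $k$ through strands occurs in $Y$ at some $(i',j')$, and $\Tor_n(S_a\otimes_\Lambda\sB(D),S_b)$ is nonzero in degree $j+d-j'$ for one of $n=i'-i\pm1$.
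\end{enumerate}
\end{lem}
\begin{proof}
Let $M=S_a\otimes_\Lambda\sB(Y)$, a complex of right modules. For each $b'$, the complex of left modules $\sB(Y)\epsilon_{b'}$ is homotopy equivalent to $\Lambda\epsilon_{b'}\otimes\cS(Y')$. So the composition factors of $H(M)$ are copies of $S_a$, one for each generator of $H(\cS(Y'))$. Thus (i) holds if $M\otimes^L_\Lambda S_b$ has homology in bidegree $(i,j+d)$.

This homology is the limit of a spectral sequence whose first page has $\Tor_n(M^{i'},S_b)$ in total degree $i'-n$. Matchings with fewer than $k$ through strands contribute nothing. Among those with exactly $k$, only $c_a\bar c_b$ contributes, and each occurrence gives one class with $n=0$. Only the first differential can connect two such classes, and by minimality it does not. If (ii) fails, there are no other classes in bidegrees $(i\pm1,j+d)$. The class of the given occurrence then survives.
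\end{proof}

\begin{lem}\label{lem:tau4}
Let $N\ge5$, and let $Y_N$ be the minimal complex of $\tau_4^N$.
\begin{enumerate}
\item[(a)] A matching that occurs in $Y_N$ at $(i,j)$ with $i\ge8-2N$ has no through strands, and satisfies $i\le0$ and $j\le-2-\lfloor3|i|/2\rfloor$.
\item[(b)] There are chain maps $\phi:Y_N\to1_4$ and $\gamma:q^{-4}1_4\to Y_N$ with $\phi\gamma=(x_1+x_2+h)(x_3+x_4+h)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The twist $\tau_4$ has eight negative and four positive crossings. Its complex lies in degrees at most $4$, and contains $1_4$ only in degree $-8$. If $D$ has no through strands then $[\tau_4D]\simeq D$. If $D=c_a\bar c_b$ has two, then $\tau_4D$ is isotopic to $c_a\tau_2\bar c_b$, whose only term with through strands has degree $-2$. By induction on $N$, the matching $1_4$ occurs in $Y_N$ only in degree $-8N$, and all matchings with through strands occur in degrees at most $6-2N$. Now apply Lemma~\ref{lem:tor} with $k=0$ and $Y'$ the empty tangle. For $i\ge 8-2N$ alternative (ii) is impossible, and (i) with \eqref{eq:tor0} gives the inequalities.

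(b) Define $\sB_R$ and $\Lambda_R$ as for $k=0$, but without setting $h=0$. Since $Y_Nc_b\simeq c_b$ and $\bar c_aY_N\simeq\bar c_a$, the homology of $\sB_R(Y_N)$ is a bimodule $B$ in homological degree $0$, with $B\epsilon_b\cong\Lambda_R\epsilon_b$ and $\epsilon_aB\cong\epsilon_a\Lambda_R$. Let $\beta$ be the sum of the degree zero generators of the two modules $\epsilon_aB\epsilon_a$. It freely generates $B$ on each side, and commutes with the idempotents. It commutes with the saddles, because $\epsilon_aB\epsilon_b$ is one-dimensional in degree $-1$ for $a\neq b$. It commutes with $z$, because the first strand passes through an even number of crossings. These elements generate $\Lambda_R$ over $R$, so $B\cong\Lambda_R$ as a bimodule.

By (a), $Y_N$ vanishes in positive degrees. So we have a bimodule surjection $\sB_R(Y_N^0)\to\sB_R(1_4)$ that vanishes on boundaries. The functor $\sB_R$ is bijective on morphisms $c_a\bar c_b\to1_4$, as both morphism spaces are identified with $\epsilon_a\Lambda_R\epsilon_b$. All terms of $Y_N^0$ and $Y_N^{-1}$ have the form $c_a\bar c_b$. Hence the surjection comes from a chain map $\phi$. By projectivity, the pair of saddles $q^{-2}e_1e_3\to1_4$ lifts through $\phi$ to $Y_N^0$. Let $\gamma$ be the pair of saddles $q^{-4}1_4\to q^{-2}e_1e_3$ followed by this lift.
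\end{proof}

For $k=2,4$, let $E_k$ consist of $k$ alternately oriented vertical strands and one circle around them.

\begin{lem}\label{lem:ring}
\emph{(a)} The homology of $\cS[E_k]$ has dimension two, with generators in bidegrees $\pm(k,k+1)$.

\emph{(b)} If $1_4$ or $e_2$ occurs at $(i,j)$ in the minimal complex of $E_4^2$, and $i\ge0$, then $j\le2i$.
\end{lem}
\begin{proof}
(a) Resolve the $k$ crossings on the upper half of the circle. If two neighbors are resolved differently, the tangle has a turnback at the top or, after a Reidemeister II move, at the bottom. Then $\cS$ of its complex is acyclic. The other two resolutions are isotopic to braids, and each contributes dimension one. So the dimension is at most two.

Each of the two extreme resolutions of $E_k$ is $1_k$ with one extra circle. The functor $\cS$ kills every adjacent edge map, apart from those that merge or split this circle. So the label $x$ on the circle of the first resolution is a nonzero class in bidegree $(-k,-k-1)$. Dually, the label $1$ in the last resolution is a nonzero class in bidegree $(k,k+1)$.

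(b) By (a), $1_4$ occurs only at $(0,0)$ and $\pm(8,10)$, and the homology of $\cS[E_2^2]$ lies at $(0,0)$ and $\pm(4,6)$. This settles the case of $1_4$. For $e_2$, apply Lemma~\ref{lem:tor} with $k=2$ and $Y'=[E_2^2]$. By \eqref{eq:tor2},
\[j+1\le j'-\lfloor4n/3\rfloor\]
for some $n\ge0$. Here either $j'=0$, or $j'=6$ and $n=4-i$, or $j'=10$ and $n\ge7-i$. In every case $j+1\le(4i+4)/3<2i+2$.
\end{proof}

\subsection{Untwisting maps}
Suppose that $T$ is obtained by inserting twists $\tau_2^n$ and $\tau_4^N$, with $N\ge5$, into a diagram isotopic to a crossingless diagram $D$. We use the complexes \eqref{eq:tau2} and $Y_N$ for these twists. Applying $\phi$ in every box, and then a homotopy equivalence, gives an \emph{untwisting map} $f:[T]\to D$. It preserves both gradings. A planar composite of untwisting maps is an untwisting map.

\begin{lem}\label{lem:untwist}
Let $f:\Cr(K)\to R$ be an untwisting map for a knot $K$. If $f$ sends every cycle into $h^mR$, then $s(K)\le-2m$.
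\end{lem}
\begin{proof}
Remove the twists one box at a time. At each step $\phi\gamma$ is homotopic to $h$ or $h^2$, so $\phi$ is surjective on homology once $h$ is inverted. Hence $f$ sends the generator of the homology modulo torsion to a nonzero element of $h^mR$.
\end{proof}

\section{Knots from Boolean formulas}\label{sec:knots}
By a \emph{band} we mean two parallel, oppositely oriented strands together with an embedded strip between them that meets no other strand. If a band ends in a disk that meets no other strand, we say that it has a \emph{free end}. It can then be retracted along itself, however it is twisted or linked.

\subsection{Lassos}
Let $\alpha$ be an arc in a diagram that crosses some alternately oriented strands and then ends on a strand $\sigma$. Near $\alpha$, draw two parallel circles around the crossed strands. Join the inner circle to the outer one by surgery along a short planar band, the \emph{clasp}. Join the outer circle to $\sigma$ in the same way by a second band, the \emph{neck}. We call the result the \emph{lasso} along $\alpha$; see Figure~\ref{fig}. It changes $\sigma$ only by an isotopy. Placing $e$ in both the clasp and the neck recovers the two circles. With any number of full twists in the neck, we have the following.
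\begin{enumerate}
\item[(L1)] If the clasp is unchanged, the lasso can be retracted into $\sigma$. Indeed, the annulus between the circles is slit open at the clasp.
\item[(L2)] If the encircled strands have been pulled out, the lasso can be retracted even if the clasp is twisted or tangled. Indeed, the inner circle gives the clasp a free end, and then the outer circle gives the neck one.
\end{enumerate}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.8]
\draw[thick] (-.2,0)--(-.2,1.8) (.2,0)--(.2,1.8);
\draw[thick,rounded corners=2pt,preaction={draw,white,line width=4pt}]
(4,1.8)--(4,.15)--(2.6,.15)--(2.6,1)--(1.5,1)--(1.5,.5)--(2.1,.5)--(2.1,-.5)--(-.9,-.5)--(-.9,.5)--(1.2,.5)--(1.2,1)--(-1.4,1)--(-1.4,-1)--(2.6,-1)--(2.6,-.15)--(4,-.15)--(4,-1.8);
\draw[thick,preaction={draw,white,line width=4pt}] (-.2,0)--(-.2,-1.8) (.2,0)--(.2,-1.8);
\draw[gray] (1.05,.62) rectangle (1.65,.88);
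\draw[gray] (3,-.32) rectangle (3.6,.32);
\node at (1.35,1.35) {\small clasp};
\node at (3.3,.62) {\small neck};
\node at (4.3,-1.5) {$\sigma$};
\begin{scope}[xshift=9cm]
\draw[thick] (0,0) circle (1.5);
\draw[thick] (0,0) circle (1.75);
\draw[dashed] (-30:1.95)--(-30:1.3)--(210:1.3)--(210:2.05) arc (210:90:2.05)--(90:1.75);
\draw[dashed] (-90:1.2)--(-90:2.25) arc (-90:30:2.25)--(30:1.2) arc (30:90:1.2)--(90:1.5);
\draw[line width=3pt] (60:1.5)--(60:1.75);
\fill (76:1.75) circle (.06);
\node at (57:2.1) {$a_3$};
\node at (0,-.4) {$\alpha_1$};
\node at (-30:2.65) {$\alpha_2$};
\end{scope}
\end{tikzpicture}
\caption{Left: a lasso around two strands. Right: the arcs and the band that define $J_*$.}\label{fig}
\end{figure}

Take the left diagram of Figure~\ref{fig}, and regard the two encircled strands as a band $Z$. Replace $\sigma$ by its blackboard double, a band $a$. The clasp and the neck now have four alternately oriented strands each. Insert $\tau_4^N$ in both, and call the resulting $(4,4)$-tangle $A_N$. Both $Z$ and $a$ are still bands. If $Z$ is deleted, the isotopy (L2) straightens $a$, since each twist is capped off on one side when its turn comes. The tangle $A_0$ is isotopic to $1_4$.

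\subsection{A knot with three bands}
Take a thin round annulus $\mathbb B$ in the plane, and describe positions on it as on a clock face. Draw two disjoint arcs, as on the right of Figure~\ref{fig}.
\begin{itemize}
\item The arc $\alpha_1$ starts just outside $\mathbb B$ at $4$, crosses $\mathbb B$, follows a chord to $8$, and crosses $\mathbb B$ again. It then runs clockwise and ends on the outer circle at $12$.
\item The arc $\alpha_2$ starts just inside $\mathbb B$ at $6$, crosses $\mathbb B$, runs counterclockwise to $2$, and crosses $\mathbb B$ again. It continues counterclockwise and ends on the inner circle at $12$.
\end{itemize}
Join the two circles of $\partial\mathbb B$ by surgery along a radial band $a_3$ at $1$. This gives a crossingless circle $U$, which bounds the slit annulus. Put the basepoint on the outer circle between $12$ and $1$. Add lassos along $\alpha_1$ and $\alpha_2$, each around four strands. Call their clasps $a_1$ and $a_2$, and insert $\tau_2^5$ in each neck. Denote this diagram, cut open at the basepoint, by $J_*$. Let $J$ be the knot obtained by also inserting $\tau_2$ in each of $a_1,a_2,a_3$.

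\begin{lem}\label{lem:brunnian}
Suppose that two of the bands $a_1,a_2,a_3$ are lifted off the diagram $J_*$ and re-embedded in any way above or outside it, possibly tangled there with other strands. If the third band is unchanged, the resulting arc can be isotoped to a trivial arc without moving the other strands.
\end{lem}
\begin{proof}
Suppose that $a_3$ is unchanged. The part of the slit annulus from $12$ counterclockwise to $1$ is a band with a free end. Retracting it empties both lassos, and (L2) removes them.

Suppose that $a_1$ is unchanged. Remove the first lasso by (L1). The region between $\alpha_2$ and the part of $\mathbb B$ from $2$ to $6$ is now empty, so this part can be pushed out of the second lasso. Remove that lasso by (L2). The inner circle of $\mathbb B$ now gives $a_3$ a free end, and we retract it.

If $a_2$ is unchanged, argue in the same way with $\alpha_1$ and the part of $\mathbb B$ from $4$ to $8$.
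\end{proof}

\subsection{The knot of a formula}
A \emph{formula} $\Phi$ in variables $v_1,\dots,v_n$ is a list of \emph{clauses}. Each clause is a list of one or three \emph{literals} $v_i$ or $\bar v_i$, with repetitions allowed.

Take $n$ blocks of six vertical strands each, numbered $1,\dots,6$ within a block. In each block, join the pairs $(1,4)$, $(2,3)$, $(5,6)$ at the bottom and the pairs $(2,5)$, $(3,4)$ at the top. At the top, also join strand $6$ of each block to strand $1$ of the cyclically next block. The result is a crossingless circle, which visits the strands of each block in the order
\begin{equation}\label{eq:order}
1,\ 4,\ 3,\ 2,\ 5,\ 6.
\end{equation}
In block $i$, strands $1,2$ form the band of the literal $v_i$, and strands $4,5$ form the band of $\bar v_i$.

To a clause $\kappa$ we assign a tangle $T_\kappa$ on the $6n$ strands. If $\kappa=(\ell)$, it is a twist $\tau_2$ in the band of $\ell$. If $\kappa=(\ell_1,\ell_2,\ell_3)$, tie $J_*$ into the rightmost strand. For $m=1,2,3$, at three different heights, do the following. Pull a short piece of $a_m$ over the diagram $J_*$ to its left edge. Pull a short piece of the band of $\ell_m$ to the right, over the intervening strands, until the two pieces are vertical and adjacent. Replace them by the product $A_N^{12}$, with $Z=\ell_m$ and $a=a_m$.

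Let $K_{\Phi,N}$ be the knot obtained by stacking the tangles $T_\kappa$ and closing up as above. Let $c_0$ be the number of crossings of $K_{\Phi,0}$, and define
\[K_\Phi=K_{\Phi,N}\qquad\text{with}\qquad N=c_0+5.\]
This diagram can be written down in polynomial time.

\begin{lem}\label{lem:moves}
Fix $N$.
\begin{enumerate}
\item[(a)] Deleting a one-literal clause changes $K_{\Phi,N}$ by one crossing change in the diagram, followed by an isotopy.
\item[(b)] If the negation of a literal $\ell$ does not occur in $\Phi$, then deleting all clauses that contain $\ell$ does not change the knot type of $K_{\Phi,N}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is clear. In (b), the band of the negation of $\ell$ is straight, and so is strand $3$ of that block. If $\ell=v_i$, the band of $\ell$ turns at the bottom into the strip between strands $3$ and $4$, which is capped off at the top. If $\ell=\bar v_i$, it turns at the top into the strip between strands $2$ and $3$, which is capped off at the bottom. Other bands only pass over these strips. So the band of $\ell$ has a free end, and we retract it out of all the tangles $T_\kappa$.

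This removes the twists of the clauses $(\ell)$. In a clause with $\ell_m=\ell$, the band $Z$ has left the $m$-th copy of $A_N^{12}$, so $a_m$ can be returned to its original position. By Lemma~\ref{lem:brunnian} the rightmost strand can be straightened, and then so can the other bands of that clause. Finally, push the band of $\ell$ back out along its straight track.
\end{proof}

\section{Lower bound for unknotting number}\label{sec:lower}
A set $S$ of literals \emph{doubles} the variable $v$ if it contains both $v$ and $\bar v$. Let $\mu(\Phi)$ be the least number of variables doubled by a set of literals that meets every clause of $\Phi$. This section proves the following bound.

\begin{thm}\label{thm:lower}
For every formula $\Phi$ we have $s(K_\Phi)\le-2\mu(\Phi)$. In particular, $u(K_\Phi)\ge\mu(\Phi)$.
\end{thm}

We treat in turn the knot $J$, the tangle $A_N$, and the tangle of a clause.

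\begin{lem}\label{lem:J}
$s(J)\le-2$.
\end{lem}
\begin{proof}
Let $W$ be the five-strand tangle formed by a lasso around four strands, with $\tau_2$ in the clasp and $\tau_2^5$ in the neck. Place the complexes \eqref{eq:tau2} in these two boxes. A piece with $1_2$ in the clasp is isotopic to a crossingless diagram, so it contributes only in homological degrees at most $-2$. A piece with $1_2$ in the neck has eight positive crossings, so it lies in degrees at most $8-10=-2$. Every other piece is
\[t^{-i}q^{-2i-2}[E_4^2\sqcup1_1]\qquad\text{for some }i\ge0.\]
Thus the minimal complex of $W$ consists in degree zero of terms $q^jD\sqcup1_1$. By Lemma~\ref{lem:ring}(b), $j\le-2$ if $D$ is $1_4$ or $e_2$. The undotted basic cobordisms from these two matchings to $1_4$ have degrees $0$ and $-1$. So on such terms, every summand of the untwisting map of $W$ has a dot or a factor $h$. Any other $D$ is of one of two kinds. Either it has a turnback joining the points $1,2$ or the points $3,4$, or it is the matching $D_0$ with two nested turnbacks at each end.

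Form the untwisting map $f$ from $J$ to $U$ out of two copies of this map and the saddle $\phi$ at $a_3$. It is an $R$-linear combination of connected cobordisms. Those with a dot vanish in the reduced complex. Consider a summand with no dot and no factor $h$. It is a cobordism $\Sigma$ to $\partial\mathbb B$, followed by the saddle at $a_3$ that merges the two circles of $\partial\mathbb B$.

In each lasso, strands $1,2$ lie on different circles of $\partial\mathbb B$, and so do strands $3,4$. So if one of the two matchings is of the first kind, then $\Sigma$ already connects the two circles, and the last saddle creates a handle. Otherwise both matchings are $D_0$. The source is then the blackboard double of the curve obtained from the core of $\mathbb B$ by surgery along the chords from $4$ to $8$ and from $2$ to $6$. Their ends interleave, so this curve is connected. The cobordism has five saddles and three boundary circles, so it has genus two.

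A handle is multiplication by $h$. Hence $f$ is divisible by $h$, and Lemma~\ref{lem:untwist} applies.
\end{proof}

Let $Y_N'$ be the subcomplex of $Y_N$ in degrees at least $8-2N$. By Lemma~\ref{lem:tau4}, its terms have no through strands. For a diagram $T$ containing twists $\tau_4^N$, let $[T]'\subset[T]$ be the subcomplex obtained by using $Y_N'$ in place of each $Y_N$.

No strand of a term of $[A_N]'$ passes through the neck. So after removing circles, each term is a disjoint union $D_Z\sqcup D_a$ of two $(2,2)$-matchings. Morphism spaces between such unions are tensor products. We may therefore apply $\cS$ to the first factor alone. This gives a functor $\cS_Z$ to $(2,2)$-tangles modulo $h$, which is compatible with stacking.

\begin{lem}\label{lem:A}
Let $f:[A_N]'\to1_4$ be the restriction of an untwisting map. Then, modulo $h$, the stacked map
\[\cS_Z(f)^{12}:\big(\cS_Z[A_N]'\big)^{12}\to1_2\]
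factors up to homotopy through $\phi:[\tau_2]\to1_2$.
\end{lem}
\begin{proof}
We first show that $\cS[A_N]'$ has no homology in bidegree $(0,j)$ with $j\ge0$. Choose a term of $Y_N'$ in each of the two boxes. The part of $a$ to the left of the neck becomes a family of disjoint curves on an untwisted annulus around $Z$. The doubled inner circle gives two essential curves or one trivial curve. The doubled outer circle gives two essential curves or at most two trivial curves. So the piece is isotopic to $E_2^r\sqcup D_a$ together with at most three split circles, and with at most two if $r>0$.

Suppose that $r>0$, and consider the quantity $j-\frac32i$. By Lemma~\ref{lem:tau4}(a) each box contributes at most $-\frac32$ to it. By Lemma~\ref{lem:ring}(a) each factor $E_2$ contributes $0$. Each split circle contributes at most $1$. The total is at most $-1$, so $j<0$ when $i=0$. If $r=0$, then $i=0$ forces both boxes into degree zero, and $j\le-2-2+3<0$. This proves the claim.

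Let $P$ be the quotient of the minimal complex of $\cS_Z[A_N]'$ by its terms of positive homological degree. Then $\cS_Z(f)$ factors up to homotopy through a chain map $p:P\to1_2$. By the claim, the components of $p$ on terms $1_2$ lie in the ideal $(x_1,x_2)$. The cube of this ideal is zero modulo $h$. In a product of matchings, $1_2$ arises only as a product of copies of $1_2$. So $p^3$ factors through the quotient $P'$ of $P^3$ by its terms $1_2$ of homological degree zero. Hence $p^{12}$ factors through $P''=(P')^4$, in which $1_2$ occurs only in degrees at most $-4$.

Let $Q$ be the cone of $\phi$. It has the form $1_2\to e\to e\to1_2$ and lies in degrees $-3,\dots,0$. The complex $\Hom(e,Q)$ is acyclic. Indeed, up to shifts it is the exact sequence
\[\mathbf A\xrightarrow{\ \Delta\ }\mathbf A\otimes\mathbf A\xrightarrow{\ x\otimes1+1\otimes x\ }\mathbf A\otimes\mathbf A\xrightarrow{\ m\ }\mathbf A,\qquad\mathbf A=\F[x]/(x^2).\]
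The terms $1_2$ of $P''$ contribute to $\Hom(P'',Q)$ only in positive degrees. So this complex has no homology in degree zero. The composite $P''\to1_2\to Q$ is therefore null-homotopic, which gives the factorization.
\end{proof}

For a set $S$ of literals, let $e_S$ be the matching obtained from $1_{6n}$ by placing $e$ in the band of each literal of $S$.

\begin{lem}\label{lem:clause}
For each clause $\kappa$, the complex $[T_\kappa]'$ is homotopy equivalent to one on which every nonzero component of the untwisting map has source $q^je_S$, where $S\subset\kappa$ and either $S\ne\emptyset$ or $j<0$.
\end{lem}
\begin{proof}
For a one-literal clause this is the definition of $\phi$. Otherwise, let $G$ be the subtangle of $T_\kappa$ formed by $J_*$ and the three copies of $A_N^{12}$. Without its twists, $G$ is isotopic to $\one=1_2\sqcup1_2\sqcup1_2\sqcup1_1$. Choose the untwisting map $f:[G]'\to\one$ that first untwists each copy of $A_N$ and then untwists $J_*$. Every term of $[G]'$ is a shift of $D_1\sqcup D_2\sqcup D_3\sqcup1_1$ with $D_m\in\{1_2,e\}$.

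On such terms, the functor $\cS$ for $\one$ applies $\cS_Z$ three times, and then takes the reduced complex modulo $h$ of what remains. By Lemma~\ref{lem:A}, $\cS(f)$ factors up to homotopy through an untwisting map $\Cr(J)/h\to\F$, for the diagram of $J$ with its three bands pulled to the left. We may begin this map with $\phi$ at $a_3$. Removing that twist unknots $J$, by Lemma~\ref{lem:brunnian}. So Lemmas~\ref{lem:J} and~\ref{lem:divisible} show that $\cS(f)$ is null-homotopic.

Let $X$ be the minimal complex of $[G]'$. Then $\cS(X)$ has zero differential, so $f$ vanishes on the terms $\one$ of $X$ at $(0,0)$. It vanishes on the terms $q^j\one$ with $j>0$ for degree reasons.

Now place $X$ in the rest of the diagram $T_\kappa$. Each piece is isotopic to a crossingless diagram, by pulling the three bands back. Its minimal complex is a sum of shifts of some $e_S$ with $S\subset\kappa$, in the homological degree of the corresponding term of $X$. The case $S=\emptyset$ arises only from a term $q^j\one$, and gives $q^j1_{6n}$. Replace each piece by its minimal complex as in Section~\ref{sec:BN}. Only the pieces from $X^0$ have degree zero. The equivalence is filtered and $f$ vanishes on $X^i$ for $i>0$. So the untwisting map vanishes on a piece from $X^0$ whenever $f$ vanishes on the corresponding term.
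\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A term of $[K_\Phi]$ outside $[K_\Phi]'$ has homological degree at most $7-2N+c_0<0$. So every cycle of degree zero lies in the subcomplex. By Lemma~\ref{lem:untwist}, it suffices to show that the untwisting map $f$ is divisible by $h^{\mu(\Phi)}$ after each $[T_\kappa]'$ is replaced by the complex of Lemma~\ref{lem:clause}.

Expand the map of each clause in basic cobordisms. Each resulting summand of $f$ is $h^r$ times a cobordism $\Sigma$ to the crossingless circle, and $\Sigma$ is connected. If it has a dot, it vanishes in the reduced complex. Otherwise it consists of saddles in the bands of some literals. Let $S$ be the set of these literals, and let $g$ be the number of variables that $S$ doubles.

By Lemma~\ref{lem:clause}, every clause that misses $S$ contributes a factor $h$. So there are at most $r$ such clauses. Adding one literal from each of them to $S$ shows that
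\[\mu(\Phi)\le g+r.\]
For each doubled variable $v$, choose one saddle in the band of $v$ and one in the band of $\bar v$. Reorder $\Sigma$ so that these $2g$ saddles come last. By \eqref{eq:order}, the ends of the two saddles of each pair interleave along the circle, and different pairs lie in different blocks. So the last part of $\Sigma$ is a cobordism of genus $g$ from a circle to a circle, which is multiplication by $h^g$. The summand is therefore divisible by $h^{g+r}$.
\end{proof}

\section{Circuits and approximation}\label{sec:circuits}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Suppose that $\Gamma$ has $r$ inputs. Take $r$ copies of its gates, all sharing the same inputs. Introduce a variable for each input and for each gate of each copy. Give these variables the following \emph{defining clauses}:
\[\begin{array}{ll}
(\bar z)&\text{for an input }z,\\
(\bar y,v,v')&\text{for a gate }y=v\vee v',\\
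(\bar y,v,v)\ \text{ and }\ (\bar y,v',v')\quad&\text{for a gate }y=v\wedge v'.
\end{array}\]
Add the clause $(y)$ for the output $y$ of each copy. Call this formula $\Phi$, and put $K_\Gamma=K_\Phi$.

We claim that $\mu(\Phi)\ge w(\Gamma)$. Let $S$ meet every clause. As $w(\Gamma)\le r$, we may assume that $S$ doubles fewer than $r$ variables. Then it doubles no gate in some copy. Set an input $z$ to $1$ when $z\in S$. By induction along that copy, every gate $y\in S$ has value $1$, and this includes the output. Each input in $S$ is doubled, because of the clause $(\bar z)$. This proves the claim.

Next we show that $u(K_\Gamma)\le w(\Gamma)$. Choose an accepted input with $w(\Gamma)$ ones. Delete the clause $(\bar z)$ of each true input by a crossing change. Now go through the true variables in order, from the inputs to the outputs. When we reach $v$, all its defining clauses have been deleted, since for a gate each of them contains an earlier true variable. So $\bar v$ no longer occurs, and Lemma~\ref{lem:moves}(b) deletes all clauses containing $v$. In particular the output clauses are deleted. Only defining clauses of false variables remain. If $v$ is the last variable that still has one, then the literal $v$ does not occur, and we can delete the clauses containing $\bar v$. Repeating this gives the empty formula, whose knot is trivial.

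Together with \eqref{eq:s} and Theorem~\ref{thm:lower}, we get
\[u(K_\Gamma)\le w(\Gamma)\le\mu(\Phi)\le-s(K_\Gamma)/2\le g_4(K_\Gamma)\le u(K_\Gamma).\]

It remains to compute the Alexander polynomial. In $K_0=K_{\Phi,0}$ the tangles of the three-literal clauses are trivial. The one-literal clauses involve distinct variables, so $K_0$ is unknotted by Lemma~\ref{lem:moves}(b). The knot $K_\Gamma$ is obtained from it by $-1/N$ surgery on circles around the four-strand boxes. Each circle bounds a disk that meets a band $a$ twice. Tube this disk along the part of $a$ that goes around $Z$, using thinner tubes for necks than for clasps. We get disjoint punctured tori in the complement of $K_0$. Curves on them link only entire bands, so they have linking number zero with $K_0$. Hence the tori lift to the infinite cyclic cover, and the lifted circles form a boundary link there. The surgery keeps the first homology of the cover trivial, so the Alexander polynomial is $1$.
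\end{proof}

From now on we allow constants and gates with any number of inputs. If the circuit computes a nonconstant function, these can be removed in polynomial time.

\begin{lem}\label{lem:gap}
Given a 3-SAT instance $\Psi$ and an integer $L\ge1$, one can construct a monotone circuit $\Gamma$ and an integer $k\geq 1$, in time polynomial in $L$ and the size of $\Psi$, such that $w(\Gamma)\le k$ if $\Psi$ is satisfiable, and $w(\Gamma)>Lk$ otherwise.
\end{lem}
\begin{proof}
Suppose that $\Psi$ has $n$ variables and at least one clause. Put $\lambda=2Ln$, choose a prime $p$ between $4\lambda^2n$ and $8\lambda^2n$, and let $k=np$.

A bit string $b=b_1\cdots b_i$ assigns values to the first $i$ variables. We attach to it some \emph{features}. For $a\in\F_p$, let $b(a)=\sum_mb_ma^{m-1}\in\F_p$. For a clause $\kappa$, let $b(\kappa)$ be $1$ if $b$ already satisfies $\kappa$, and $0$ if not. When a bit is appended, the new value of a feature depends only on its old value, the bit and the length. Two distinct strings of the same length agree at fewer than $n$ points of $\F_p$. So for any set of at most $2\lambda$ strings of the same length, the map $b\mapsto b(a)$ is injective for more than half of all $a\in\F_p$.

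The circuit has inputs $z_{i,a,y}$ for $1\le i\le n$ and $a,y\in\F_p$. It has gates $F_i(\xi,v;\xi',v')$ and $G_i(\xi,v;\xi',v')$ for all features $\xi,\xi'$ and all possible values $v,v'$. A string $b$ of length $i$ \emph{witnesses} such a gate if $b(\xi)=v$ and $b(\xi')=v'$. The gates $G_0$ are constants, equal to $1$ exactly when the empty string witnesses them. The gate $F_i(\xi,v;\xi',v')$ is the OR of those gates $G_{i-1}(\xi,v_0;\xi',v_0')$ for which appending some bit changes $(v_0,v_0')$ to $(v,v')$. Define
\[G_i(\xi,v;\xi',v')=\bigwedge_{a\in\F_p}\ \bigvee_{y\in\F_p}\Big(z_{i,a,y}\wedge F_i(a,y;\xi,v)\wedge F_i(a,y;\xi',v')\Big).\]
The output is
\[\Big(\bigwedge_{a\in\F_p}\ \bigvee_{y\in\F_p}\ \bigwedge_{\kappa}G_n(a,y;\kappa,1)\Big)\ \vee\ \bigwedge_{i,a,y}z_{i,a,y}.\]
The last term only serves to make the function nonconstant.

Suppose that $\Psi$ has a satisfying assignment. For each of its initial segments $b$, of length $i$, set the inputs $z_{i,a,b(a)}$ to $1$. By induction on $i$, every gate witnessed by such a segment is true. So the output is true, and $w(\Gamma)\le k$.

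Conversely, consider an accepted input with at most $Lk$ ones. Since $p>L$, the last term of the output is false. We construct sets $B_i$ of at most $\lambda$ strings such that every true gate $G_i$ has a witness in $B_i$. Let $B_0$ consist of the empty string. Given $B_{i-1}$, let $B$ be the set of its one-bit extensions. Every true gate $F_i$ has a witness in $B$. Fewer than half of all $a\in\F_p$ have more than $\lambda$ true inputs $z_{i,a,y}$. So we can choose $a$ with at most $\lambda$ of them, such that $b\mapsto b(a)$ is injective on $B$. Put
\[B_i=\{b\in B: z_{i,a,b(a)}=1\}.\]
If $G_i(\xi,v;\xi',v')$ is true, look at its factor for this $a$. It provides a true input $z_{i,a,y}$ and two true gates $F_i$. Their witnesses both take the value $y$ at $a$. So they are the same string, which lies in $B_i$ and witnesses the gate $G_i$.

Finally, choose $a$ such that $b\mapsto b(a)$ is injective on $B_n$. For some $y$, all the gates $G_n(a,y;\kappa,1)$ are true. They have a common witness, and it satisfies $\Psi$.
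\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a 3-SAT instance $\Psi$, apply Lemma~\ref{lem:gap} with $L\ge2$ equal to its size, and then apply Theorem~\ref{thm:realize}. The resulting diagram has $c\le L^C$ crossings, for an absolute constant $C$. Put $\delta=1/C$. If $\Psi$ is satisfiable then $u(K_\Gamma)\le k$. Otherwise $u(K_\Gamma)>Lk\ge c^\delta k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:param}]
Deciding whether $w(\Gamma)\le k$ is $\mathrm{W[P]}$-complete \cite{ADF}. The following argument of Marx \cite{Mar} creates a gap. Let $k'=\max(k,F(k))$. Adding unused inputs, assume that $\Gamma$ has $r>k'$ inputs. By \cite{AYZ}, one can list in time $2^{O(k')}r^{O(1)}$ a family of maps $\theta$ from the inputs to $\{1,\dots,k'\}$, such that every set of at most $k'$ inputs is mapped injectively by some $\theta$. For a $k$-element set $I\subset\{1,\dots,k'\}$, let $\Gamma_{\theta,I}$ be $\Gamma$ with the inputs outside $\theta^{-1}(I)$ set to zero. Let $\Gamma'$ be the OR of $\bigwedge_\theta\bigvee_I\Gamma_{\theta,I}$ with the AND of all inputs.

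If $w(\Gamma)\le k$ then $w(\Gamma')\le k$. If $\Gamma'$ accepts an input with at most $k'$ ones, then a map $\theta$ that is injective on them shows that $w(\Gamma)\le k$. Now apply Theorem~\ref{thm:realize} to $\Gamma'$.
\end{proof}

\section{Examples}\label{sec:examples}
The formula with the two clauses $(v)$ and $(\bar v)$ has $\mu=1$. Its knot is the left-handed trefoil, drawn with four crossings.

Consider a finite set and a family of two- and three-element subsets. Take a clause $(\bar v)$ for each element, and for each subset a clause that lists its elements, with one of them repeated if there are only two. Then $\mu$ is the least number of elements needed to meet all the subsets. By Lemma~\ref{lem:moves}, that many crossing changes unknot the knot of the formula. So every graph gives a knot whose unknotting number and slice genus both equal its vertex cover number.

For the seven lines of the Fano plane this construction gives a knot with $u=g_4=3$, although no two of the lines are disjoint. For the family of all triples in an $n$-element set it gives a knot with $u=g_4=n-2$ and $n$ marked crossings, any $n-2$ of which unknot it.

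\end{document}
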